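# Singularity of hitting measures for random walks with exponential tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every closed hyperbolic surface there is a finite constant $A$ with the following property: each generating random walk on its fundamental group whose steps have a finite exponential moment of order $A$ has a singular hitting measure on the circle. In particular, the singularity conjecture holds on these groups for all walks with superexponential moments. Since Lebesgue measure is the hitting measure of a walk with a small exponential moment, the result is optimal up to the value of $A$. The same theorem holds for cocompact complex hyperbolic lattices with positive first Betti number, in every dimension. If the Betti number is positive only for a subgroup of finite index, we obtain singularity under a Gaussian moment condition.

## 1. Introduction

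In this paper, we determine how fast the steps of a random walk on a surface group can decay if the walk is to hit the circle at infinity in a non-singular measure. Exponential decay is possible, but its rate is bounded by a constant depending only on the surface. We begin by recalling what is known on the two sides of this question.

Let $\mathbb B$ be the unit ball in $\mathbb C^n$, $n\ge1$, with its invariant distance $d$. Let $m$ be normalized Lebesgue measure on $S=\partial\mathbb B$. Let $\Gamma$ be a cocompact lattice in the group of holomorphic automorphisms of $\mathbb B$, and put $\ell(\gamma)=d(0,\gamma0)$. The model case is $n=1$, where $\Gamma$ is a cocompact Fuchsian group.

We call a probability measure $\mu$ on $\Gamma$ *generating* if its support generates $\Gamma$ as a group. It has an *exponential moment* if, for some $A>0$,
$$
\sum_{\gamma\in\Gamma}\mu(\gamma)e^{A\ell(\gamma)}<\infty, \tag{1.1}
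$$
and *superexponential moments* if (1.1) holds for every $A$. Let $\mu$ be generating with an exponential moment, and let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$. Then $\gamma_1\cdots\gamma_j0$ converges almost surely to a point of $S$. The law $\nu$ of the limit is the *hitting measure*. It satisfies
$$
\nu=\sum_{\gamma\in\Gamma}\mu(\gamma)\,\gamma\nu, \tag{1.2}
$$
where $\gamma\nu$ denotes the image measure.

Walks with $\nu=m$ are obtained by discretizing Brownian motion; see Furstenberg [8], Lyons and Sullivan [20], and Ballmann and Ledrappier [1]. Connell and Muchnik [5] and Li [19, Appendix] gave related constructions for Patterson–Sullivan measures. On a cocompact lattice, the discretization yields a measure $\mu$ which satisfies (1.1) for small $A$.

On the other side is the *singularity conjecture*, which asserts that $\nu\perp m$ when $\mu$ has finite support; see Kaimanovich and Le Prince [13] and Deroin, Kleptsyn, and Navas [7]. Discreteness of the group is essential, by examples of Bourgain [4] and of Bárány, Pollicott, and Simon [2]. For surfaces with cusps, singularity goes back to Guivarc'h and Le Jan [12]. Kosenko [16] and Kosenko and Tiozzo [18] proved it for nearest neighbour walks on families of cocompact groups.

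Much of the theory of finitely supported walks, such as the criteria of Blachère, Haïssinsky, and Mathieu [3], rests on Ancona's inequalities. Gouëzel [10] extended these inequalities to superexponential moments, and showed that the Martin boundary can be pathological when the tails are only exponential. Under superexponential moments, Gouëzel, Mathéus, and Maucourant [11] proved the analogue of the conjecture for word metrics, and Gekhtman and Tiozzo [9] proved singularity for manifolds with cusps. These arguments use the integrality of the metric and the parabolic subgroups, respectively. Neither is available on a closed surface.

Our main result, Theorem 3.3, states that if $\Gamma$ has positive first Betti number $b_1(\Gamma)$, then $\nu\perp m$ for every generating $\mu$ which satisfies (1.1) with
$$
A=2\pi\|\omega\|_\infty. \tag{1.3}
$$
Here $\omega$ is any non-zero harmonic $1$-form on $\Gamma\backslash\mathbb B$ with integer periods. No symmetry of $\mu$ is assumed. Theorem 4.1 treats lattices for which only a subgroup of finite index has $b_1>0$, under a Gaussian moment condition. It applies to all cocompact Fuchsian groups and to lattices in every complex dimension.

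Both theorems include finitely supported walks. That case has been under active study for Fuchsian groups, and we claim no priority for it. Our contribution concerns walks with unbounded steps, and complex dimension $n\ge2$.

To explain the method, suppose first that $\nu=m$. Then (1.2) is a mean value identity, $u(0)=\sum\mu(\gamma)u(\gamma0)$, for holomorphic functions $u$ of slow growth. Let $F$ be holomorphic, with $F(0)=0$ and $d\operatorname{Im}F=2\pi\omega$, and let $p(\gamma)$ be its periods. Testing with $u=e^{\tau F}$ gives
$$
\sum_{\gamma\in\Gamma}\mu(\gamma)e^{\tau p(\gamma)}=1 \tag{1.4}
$$
for small $\tau$. The moment condition lets us continue (1.4) to $\tau=1$. At that point the character $e^{p}$ is positive, and (1.4) contradicts the strict convexity of the exponential function.

The main work is to obtain (1.4) when $\nu$ is merely non-singular. We show in Theorem 2.1 that $\nu$ is then a series of Poisson kernels centred on the orbit $\Gamma0$, with exponentially summable coefficients. The unknown coefficients cancel in (1.4). Ancona's inequalities are not used.

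Several ingredients have precedents. Comparing the winding of a walk with that of geodesics is the idea of [12]. Twisting by characters is standard in the counting of closed geodesics; see Phillips and Sarnak [21]. Kosenko [17] studied (1.2) by complex analysis, through Cauchy transforms. The first stage in the proof of Theorem 2.1 is analogous to the partition of unity property of solutions to two-scale equations, for which see Daubechies [6].

Section 2 contains the Poisson expansion, Section 3 the main theorem, and Section 4 the passage to subgroups of finite index. A kernel estimate is deferred to Appendix A. In Appendix B we recall the construction which shows that $A$ cannot be taken arbitrarily small.

We do not determine the best value of $A$. For lattices with $b_1(\Gamma)=0$, such as triangle groups, we do not know whether an exponential moment suffices. The method needs a complex structure, so it does not cover real hyperbolic space of dimension three or more.

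## 2. Poisson expansions

In this section, we describe the non-singular hitting measures. We first fix notation. Put $\delta(z)=1-|z|^2$, and normalize the invariant metric so that a tangent vector $v$ at $z$ has squared length
$$
\delta(z)^{-2}\big(\delta(z)|v|^2+|\langle v,z\rangle|^2\big). \tag{2.1}
$$
Then
$$
\cosh^2 d(z,a)=\frac{|1-\langle z,a\rangle|^2}{\delta(z)\delta(a)},
\qquad e^{-2d(0,z)}\le\delta(z)\le4e^{-2d(0,z)}. \tag{2.2}
$$
Gradients are taken in this metric. Fix $R_0$ such that every point of $\mathbb B$ is within distance $R_0$ of $\Gamma0$. By comparison of volumes, $\#\{\gamma:\ell(\gamma)\le R\}\lesssim e^{2nR}$.

For $a\in\mathbb B$ and $z\in\overline{\mathbb B}$, let
$$
k_a(z)=\frac{\delta(a)^n}{|1-\langle z,a\rangle|^{2n}}.
$$
On $S$, this is the invariant Poisson kernel. We use three classical facts; see Rudin [22, Secs. 3.3 and 5.4].

* **(P1)** $\gamma m=k_{\gamma0}\,m$ for every automorphism $\gamma$.
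* **(P2)** $k_a\le e^{2nd(a,a')}k_{a'}$ on $S$.
* **(P3)** If $\sigma$ is a finite measure on $S$ with absolutely continuous part $fm$, then $\int k_{r\xi}\,d\sigma\to f(\xi)$ as $r\to1$, for $m$-almost every $\xi$.

For $\eta\ge0$, let $\mathcal A_\eta$ be the convolution Banach algebra of functions $c:\Gamma\to\mathbb C$ with
$$
\|c\|_\eta=\sum_\gamma|c(\gamma)|e^{\eta\ell(\gamma)}<\infty.
$$
We write $e_\gamma$ for the unit mass at $\gamma$, so that $e_1$ is the identity. The algebra acts on finite measures by $c\cdot\sigma=\sum c(\gamma)\gamma\sigma$, and $\|c\cdot\sigma\|\le\|c\|_0\|\sigma\|$ in total variation. Thus (1.2) reads $\mu\cdot\nu=\nu$.

**Theorem 2.1 (Poisson expansion).** *Let $\mu$ be generating, with an exponential moment. If $\nu$ is not singular with respect to $m$, then there are $\eta>0$ and $b\in\mathcal A_\eta$ such that*
$$
\nu=b\cdot m=\sum_{\gamma\in\Gamma}b(\gamma)k_{\gamma0}\,m .
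$$

For the rest of the section, fix $\varepsilon\in(0,1/4]$ with $\mu\in\mathcal A_{4\varepsilon}$. Implicit constants may depend on $\Gamma$, $\mu$, and $\varepsilon$. Write $w_j=\gamma_1\cdots\gamma_j$ and $z_j=w_j0$, with $w_0=1$. The step length $L_j=d(z_j,z_{j+1})=\ell(\gamma_{j+1})$ is independent of $w_j$.

**Lemma 2.2.** *For $0<s\le1$, we have*
$$
\sum_{j\ge0}\mathbb E\,e^{-s\ell(w_j)}\lesssim\frac1s. \tag{2.3}
$$
*Moreover,*
$$
\sum_{j\ge0}\mathbb E\big[|z_{j+1}-z_j|\,e^{\varepsilon\ell(w_{j+1})}\big]<\infty. \tag{2.4}
$$
*In particular, $z_j$ converges almost surely to a point $z_\infty\in S$.*

*Proof.* Convolution by $\mu$ on $\ell^2(\Gamma)$ has spectral radius less than one, as in Kesten [15]. Indeed, it would otherwise have an approximate eigenvalue of modulus one. The moduli of the approximate eigenvectors would be almost invariant under the support of $\mu$, and hence under $\Gamma$. This is impossible, since $\Gamma$ is not amenable.

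Thus $\sup_\gamma\mathbb P(w_j=\gamma)\lesssim\rho^j$ for some $\rho<1$. It follows that $\mathbb P(\ell(w_j)\le\kappa j)\lesssim\rho^je^{2n\kappa j}$, which is summable for a small $\kappa>0$. The sum in (2.3) is therefore at most $C+\sum_je^{-s\kappa j}\lesssim1/s$.

By (2.1) and (2.2), a unit tangent vector at $z$ has Euclidean length at most $2e^{-d(0,z)}$. Integrating along the geodesic from $z_j$ to $z_{j+1}$ gives
$$
|z_{j+1}-z_j|\le2\min\big(1,e^{L_j-\ell(w_j)}\big)\le2e^{2\varepsilon(L_j-\ell(w_j))}.
$$
Hence the $j$th term in (2.4) is at most $2\,\mathbb Ee^{3\varepsilon L_j}\,\mathbb Ee^{-\varepsilon\ell(w_j)}$, and (2.4) follows from (2.3). Finally, (2.4) shows that $z_j$ converges almost surely, and (2.3) shows that $\ell(w_j)\to\infty$. ∎

The next lemma writes a localized piece of $\nu$ as a combination of translates of $\nu$.

**Lemma 2.3.** *Let $\varphi$ be Lipschitz on $\overline{\mathbb B}$ in the Euclidean metric. For $N\ge0$, define*
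$$
c_{\varphi,N}=\mathbb E\big[\varphi(z_N)e_{w_N}\big]
+\sum_{j\ge N}\mathbb E\big[(\varphi(z_{j+1})-\varphi(z_j))\,e_{w_{j+1}}\big].
$$
*Then $c_{\varphi,N}\in\mathcal A_\varepsilon$, and*
$$
c_{\varphi,N}\cdot\nu=\varphi\nu,\qquad
\limsup_{N\to\infty}\|c_{\varphi,N}\|_0\le\int|\varphi|\,d\nu .
$$

*Proof.* The first term belongs to $\mathcal A_\varepsilon$, since $\mu^{*N}$ does. The series converges absolutely in $\mathcal A_\varepsilon$ by (2.4), so its norm tends to zero as $N\to\infty$. Since $\mathbb E|\varphi(z_N)|\to\int|\varphi|\,d\nu$, the last assertion follows.

Given $\gamma_1,\dots,\gamma_j$, the law of $z_\infty$ is $w_j\nu$. For a bounded Borel function $\psi$ on $S$, we therefore have
$$
\int\psi\,d(c_{\varphi,N}\cdot\nu)
=\mathbb E\Big[\Big(\varphi(z_N)+\sum_{j\ge N}\big(\varphi(z_{j+1})-\varphi(z_j)\big)\Big)\psi(z_\infty)\Big]
=\int\varphi\psi\,d\nu. \qquad∎
$$

We apply this with $\varphi=k_{y0}$, and translate back to the origin. For $y\in\Gamma$, put
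$$
c_y=e_{y^{-1}}*c_{k_{y0},0},\qquad\text{so that}\qquad c_y\cdot\nu=y^{-1}(k_{y0}\nu). \tag{2.5}
$$
To estimate $c_y$, we need the following lemma, which is proved in Appendix A.

**Lemma 2.4.** *Uniformly for $0<s\le\varepsilon$ and $z\in\mathbb B$,*
$$
\sum_{y\in\Gamma}\delta(y0)^{n+s}\,|\nabla k_{y0}(z)|\,e^{\varepsilon d(y0,z)}\lesssim\delta(z)^s .
$$

**Proposition 2.5.** *Uniformly for $0<s\le\varepsilon$,*
$$
\sum_{y\in\Gamma}\delta(y0)^{n+s}\|c_y\|_\varepsilon\lesssim\frac1s.
$$

*Proof.* Since $k_{y0}(0)=\delta(y0)^n$ and $\ell(y^{-1}w_j)=d(y0,z_j)$, we have
$$
\|c_y\|_\varepsilon\le\delta(y0)^ne^{\varepsilon\ell(y)}
+\sum_{j\ge0}\mathbb E\big[|k_{y0}(z_{j+1})-k_{y0}(z_j)|\,e^{\varepsilon d(y0,z_{j+1})}\big].
$$
The first term contributes at most a constant times $\sum_ye^{-(4n-\varepsilon)\ell(y)}$, which is finite.

For $z$ on the geodesic segment $[z_j,z_{j+1}]$, we have
$$
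d(y0,z_{j+1})\le d(y0,z)+L_j,\qquad \delta(z)^s\lesssim e^{2\varepsilon L_j}e^{-2s\ell(w_j)}.
$$
Integrating Lemma 2.4 over this segment, we obtain
$$
\sum_y\delta(y0)^{n+s}|k_{y0}(z_{j+1})-k_{y0}(z_j)|\,e^{\varepsilon d(y0,z_{j+1})}
\lesssim L_je^{3\varepsilon L_j}e^{-2s\ell(w_j)}.
$$
We take expectations, use the independence of $L_j$ and $w_j$, and sum over $j$ by (2.3). ∎

The proof of Theorem 2.1 has two stages. We first magnify $\nu$ at a typical point, to express $m$ in terms of $\nu$. We then invert this relation by a Neumann series.

*Proof of Theorem 2.1. Stage 1.* Let
$$
E_y=\{(\xi,t)\in S\times(0,\infty): d(y0,\xi\tanh t)\le R_0\}.
$$
These sets cover $S\times(0,\infty)$. On $E_y$ we have $|t-\ell(y)|\le R_0$, and (P2) gives
$$
k_{y0}(\xi)\gtrsim k_{\xi\tanh t}(\xi)=e^{2nt}\gtrsim\delta(y0)^{-n}.
$$
Since $\int k_{y0}\,dm=1$, Chebyshev's inequality shows that $E_y$ has $dm\,dt$-measure $\lesssim\delta(y0)^n$.

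Put $M(\xi,t)=\sum_y\|c_y\|_\varepsilon\mathbf 1_{E_y}(\xi,t)$. By Proposition 2.5,
$$
\int_S\int_0^\infty2se^{-2st}M(\xi,t)\,dt\,dm(\xi)
\lesssim s\sum_y\delta(y0)^{n+s}\|c_y\|_\varepsilon\lesssim1 .
$$
As $s\to0$, the lower limit of the inner integral is at least $\liminf_{t\to\infty}M(\xi,t)$. Fatou's lemma therefore gives
$$
\liminf_{t\to\infty}M(\xi,t)<\infty\qquad\text{for almost every }\xi. \tag{2.6}
$$

Let $fm$ be the absolutely continuous part of $\nu$. Applying (P3) to the measures $|\nu-tm|$ with $t$ rational, we find that
$$
\lim_{r\to1}\int k_{r\xi}\,d|\nu-f(\xi)m|=0\qquad\text{for almost every }\xi. \tag{2.7}
$$
As $\nu$ is not singular, we can fix $\xi$ satisfying (2.6) and (2.7), with $\theta:=f(\xi)\in(0,\infty)$.

By (2.6), there are $t_i\to\infty$ and $y_i\in\Gamma$ such that $(\xi,t_i)\in E_{y_i}$ and $\sup_i\|c_{y_i}\|_\varepsilon<\infty$. By (2.5), (P1), (P2), and (2.7),
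$$
\|c_{y_i}\cdot\nu-\theta m\|=\int k_{y_i0}\,d|\nu-\theta m|\longrightarrow0. \tag{2.8}
$$
Since $\Gamma$ is discrete, closed balls of $\mathcal A_\varepsilon$ are compact in $\mathcal A_0$. After passing to a subsequence, we thus have $\|c_{y_i}-c\|_0\to0$ for some $c\in\mathcal A_\varepsilon$. By (2.8),
$$
c\cdot\nu=\theta m. \tag{2.9}
$$

*Stage 2.* By (2.8), we can choose $y=y_i$ such that
$$
\|c_y-c\|_0<\theta/4,\qquad\int k_{y0}\,d\nu>3\theta/4.
$$
Let $\tau=1/\max_{\overline{\mathbb B}}k_{y0}$ and $\varphi=1-\tau k_{y0}$. Then $\varphi\ge0$ and $\int\varphi\,d\nu<1-3\tau\theta/4$. Lemma 2.3 provides $N$ with $\|c_{\varphi,N}\|_0<1-\tau\theta/2$. Define
$$
r=c_{\varphi,N}+\tau\,e_y*(c_y-c)\in\mathcal A_\varepsilon.
$$
Then $\|r\|_0<1-\tau\theta/4$. By (2.5) and (2.9),
$$
r\cdot\nu=\varphi\nu+\tau k_{y0}\nu-\tau\theta\,ym=\nu-\tau\theta\,ym .
$$
By dominated convergence, $\|r\|_\eta<1$ for some $\eta\in(0,\varepsilon]$. Hence $e_1-r$ is invertible in $\mathcal A_\eta$, and $\nu=b\cdot m$ with $b=\tau\theta\,(e_1-r)^{-1}*e_y$. ∎

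## 3. Singularity under an exponential moment

We now test the Poisson expansion against exponentials of abelian integrals.

**Definition 3.1.** An *abelian integral* for $\Gamma$ is a holomorphic function $F$ on $\mathbb B$ such that $F(0)=0$ and
$$
F(\gamma z)=F(z)+p(\gamma),\qquad\gamma\in\Gamma,\ z\in\mathbb B.
$$
The homomorphism $p:\Gamma\to\mathbb C$ is its *period map*.

The differential of $F$ is $\Gamma$-invariant, and hence bounded. Thus $|F(z)|\le L\,d(0,z)$ for some constant $L$. If $\operatorname{Re}p=0$ or $\operatorname{Im}p=0$, then the corresponding part of $F$ is invariant and attains its maximum, so that $F=0$.

**Lemma 3.2.** *Every homomorphism $h:\Gamma\to\mathbb R$ equals $\operatorname{Im}p$ for a unique abelian integral.*

*Proof.* Uniqueness was just shown. By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_1$ of finite index. The quotient $\Gamma_1\backslash\mathbb B$ is a compact Kähler manifold. By the Hodge decomposition (see Voisin [23, Ch. 6]), every real cohomology class of degree one on it is represented by $\operatorname{Im}\alpha$ for a unique closed holomorphic $1$-form $\alpha$.

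Apply this to $h|_{\Gamma_1}$. This class is invariant under conjugation by $\Gamma$, so by uniqueness the lift of $\alpha$ to $\mathbb B$ is $\Gamma$-invariant. Hence $F(z)=\int_0^z\alpha$ is an abelian integral for $\Gamma$. The homomorphisms $\operatorname{Im}p$ and $h$ agree on a subgroup of finite index, and therefore on $\Gamma$. ∎

**Theorem 3.3 (Singularity).** *Let $h:\Gamma\to\mathbb Z$ be a non-zero homomorphism. Let $F$ be the abelian integral with period map $p=q+2\pi ih$, where $q$ is real. Let $\mu$ be generating, with an exponential moment, and suppose that*
$$
\sum_{\gamma\in\Gamma}\mu(\gamma)e^{q(\gamma)}<\infty. \tag{3.1}
$$
*Then $\nu\perp m$. In particular, $\nu\perp m$ for every generating $\mu$ which satisfies (1.1) with $A=\sup|\nabla\operatorname{Re}F|$.*

The harmonic form representing $h$ is $\omega=(2\pi)^{-1}d\operatorname{Im}F$. Since $|\nabla\operatorname{Re}F|=|\nabla\operatorname{Im}F|$, the constant $A$ is the one in (1.3).

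The proof uses the following consequence of Theorem 2.1.

**Lemma 3.4.** *Suppose that $\nu=b\cdot m$ and that $b,\mu\in\mathcal A_\eta$. Let $u$ be holomorphic on $\mathbb B$, with $|u(z)|\le e^{\eta d(0,z)}$, and define*
$$
H_u(x)=\sum_{\gamma\in\Gamma}b(\gamma)\,u(x\gamma0),\qquad x\in\Gamma.
$$
*Then $H_u(x)=\sum_\gamma\mu(\gamma)H_u(x\gamma)$ for all $x\in\Gamma$.*

*Proof.* Let $a=e_x*(e_1-\mu)*b\in\mathcal A_\eta$. By (1.2), we have $a\cdot m=0$. For $r<1$, the mean value property gives $\int u(r\zeta)\,d(\gamma m)(\zeta)=u(r\,\gamma0)$. Therefore
$$
\sum_\gamma a(\gamma)\,u(r\,\gamma0)=0 .
$$
Since $|u(r\,\gamma0)|\le e^{\eta\ell(\gamma)}$, we may let $r\to1$ by dominated convergence. The resulting identity $\sum a(\gamma)u(\gamma0)=0$ is the assertion. ∎

*Proof of Theorem 3.3.* Suppose that $\nu$ is not singular. Take $b$ and $\eta$ from Theorem 2.1, decreasing $\eta$ so that $\mu\in\mathcal A_\eta$. Comparing total masses gives $\sum b(\gamma)=1$.

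For complex $\tau$ with $|\tau|L\le\eta$, we apply Lemma 3.4 to $u=e^{\tau F}$. Then
$$
H_u(x)=e^{\tau p(x)}H_u(1),\qquad H_u(1)=\sum_\gamma b(\gamma)e^{\tau p(\gamma)}.
$$
The last sum tends to $1$ as $\tau\to0$, so it may be cancelled when $\tau$ is small. We obtain
$$
\Phi(\tau):=\sum_\gamma\mu(\gamma)e^{\tau p(\gamma)}=1 \tag{3.2}
$$
in a neighbourhood of $\tau=0$. Differentiating at $0$ and taking real parts gives
$$
\sum_\gamma\mu(\gamma)q(\gamma)=0. \tag{3.3}
$$

Next, we continue (3.2) along the interval $[0,1]$. For $0\le t<1$ and $\sigma\in\mathbb C$, convexity gives
$$
|e^{(t+\sigma)p}|\le e^{tq+|\sigma|L\ell}\le te^{q}+(1-t)e^{|\sigma|L\ell/(1-t)}.
$$
By (3.1), the right-hand side has a $\mu$-integrable majorant for $|\sigma|\le(1-t)\eta/L$. Thus $\Phi$ is holomorphic near each point of $[0,1)$, and so $\Phi=1$ on $[0,1)$. Since $|e^{tp}|\le1+e^q$ for $t\in[0,1]$, dominated convergence yields $\Phi(1)=1$.

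As $h$ is integer-valued, $e^p=e^q$. Combining $\Phi(1)=1$ with (3.3), we get
$$
\sum_\gamma\mu(\gamma)\big(e^{q(\gamma)}-1-q(\gamma)\big)=0 .
$$
Since $e^t-1-t>0$ for real $t\ne0$, the homomorphism $q$ vanishes on the support of $\mu$, and hence on $\Gamma$. Then $F=0$, which contradicts $h\neq0$.

For the last assertion, note that $A>0$ and that $q(\gamma)=\operatorname{Re}F(\gamma0)\le A\ell(\gamma)$. ∎

Together with Proposition B.1, the theorem gives the following.

**Corollary 3.5.** *Suppose that $b_1(\Gamma)>0$. Let $A_*(\Gamma)$ be the supremum of those $A$ for which some generating $\mu$ satisfying (1.1) has a non-singular hitting measure. Then*
$$
0<A_*(\Gamma)\le2\pi\min_\omega\|\omega\|_\infty<\infty,
$$
*where $\omega$ ranges over the non-zero harmonic $1$-forms with integer periods. In particular, every generating walk with superexponential moments has a singular hitting measure.*

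**Remark 3.6.** Condition (3.1) concerns only one tail of one real-valued homomorphism. For example, let $\mu$ be generating, with an exponential moment of arbitrarily small order. If the image of $\mu$ in the abelianization of $\Gamma$ is finitely supported and $b_1(\Gamma)>0$, then $\nu\perp m$.

## 4. Subgroups of finite index

For a cocompact Fuchsian group, $b_1(\Gamma)$ is twice the genus of the quotient. Theorem 3.3 therefore leaves out the groups of genus zero. Passing to the first return walk on a subgroup does not help, since this can destroy large exponential moments. We use a determinant instead.

**Theorem 4.1.** *Suppose that $\Gamma$ has a subgroup $\Gamma_0$ of finite index with $b_1(\Gamma_0)>0$. There is a constant $A=A(\Gamma)<\infty$ such that $\nu\perp m$ for every generating $\mu$ with*
$$
\sum_{\gamma\in\Gamma}\mu(\gamma)e^{A\ell(\gamma)^2}<\infty. \tag{4.1}
$$

*Proof.* Let $F=(F_1,\dots,F_g)$ be a basis of the complex vector space of abelian integrals for $\Gamma_0$, with period map $p:\Gamma_0\to\mathbb C^g$. Choose $L$ such that $|F(z)|\le L\,d(0,z)$.

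By Lemma 3.2, composition with $p$ is a bijection from the real dual of $\mathbb C^g$ onto $\operatorname{Hom}(\Gamma_0,\mathbb R)$. Since $\Gamma_0$ is finitely generated, it follows that $g\geq 1$ and that $\Lambda=p(\Gamma_0)$ is a lattice in $\mathbb C^g$. Choose $\kappa>0$ such that
$$
\sum_{\lambda\in\Lambda\setminus\{0\}}e^{-\kappa|\lambda|^2/2}\le\frac12. \tag{4.2}
$$
We show that $A=\kappa NL^2$ works, where $N$ is the index of $\Gamma_0$.

Let $t_1,\dots,t_N$ represent the cosets in $\Gamma_0\backslash\Gamma$, and define
$$
P_{ij}(\lambda)=\mu\{\gamma:\ t_i\gamma t_j^{-1}\in\Gamma_0,\ p(t_i\gamma t_j^{-1})=\lambda\},\qquad\lambda\in\Lambda.
$$
Let $Q=\det(I-P)$, computed in the commutative convolution algebra $\ell^1(\Lambda)$. Whenever $t_i\gamma t_j^{-1}\in\Gamma_0$, we have
$$
|p(t_i\gamma t_j^{-1})|^2\le2L^2\ell(\gamma)^2+C.
$$
Hence (4.1) gives $\sum_\lambda P_{ij}(\lambda)e^{\kappa N|\lambda|^2/2}<\infty$. Expanding the determinant and using $|\lambda_1+\dots+\lambda_N|^2\le N\sum|\lambda_i|^2$, we obtain
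$$
\sum_{\lambda\in\Lambda}|Q(\lambda)|e^{\kappa|\lambda|^2/2}<\infty. \tag{4.3}
$$
For a homomorphism $\chi:\Lambda\to\mathbb C\setminus\{0\}$, put $\widehat P(\chi)=\sum P(\lambda)\chi(\lambda)$. Then
$$
\det\big(I-\widehat P(\chi)\big)=\sum_{\lambda\in\Lambda}Q(\lambda)\chi(\lambda). \tag{4.4}
$$
Let $V_\chi$ be the space of functions $H$ on $\Gamma$ such that $H(\gamma x)=\chi(p(\gamma))H(x)$ for $\gamma\in\Gamma_0$. In the coordinates $(H(t_i))_{i=1}^N$, the matrix $\widehat P(\chi)$ represents the operator $H\mapsto\sum\mu(\gamma)H(\,\cdot\,\gamma)$ on $V_\chi$.

Suppose now that $\nu$ is not singular. For small $\zeta\in\mathbb C^g$, apply Theorem 2.1 and Lemma 3.4 with $u=e^{\langle F,\zeta\rangle}$. The function $H_u$ belongs to $V_\chi$ with $\chi(\lambda)=e^{\langle\lambda,\zeta\rangle}$, and it is fixed by $\widehat P(\chi)$. It is non-zero, since $H_u(1)\to1$ as $\zeta\to0$. By (4.4),
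$$
\sum_{\lambda\in\Lambda}Q(\lambda)e^{\langle\lambda,\zeta\rangle}=0 \tag{4.5}
$$
for small $\zeta$. By (4.3), the left-hand side is an entire function of $\bar\zeta$, so (4.5) holds for all $\zeta$.

We claim that $Q=0$. This is the usual diagonal dominance argument for Gaussian kernels. By (4.3), the function $X(\lambda)=|Q(\lambda)|e^{\kappa|\lambda|^2/2}$ attains its maximum at some $\lambda_0$. Take $\zeta=\kappa\lambda_0$ in (4.5), and use
$$
2\operatorname{Re}\langle\lambda,\lambda_0\rangle=|\lambda|^2+|\lambda_0|^2-|\lambda-\lambda_0|^2.
$$
Together with (4.2), this gives
$$
X(\lambda_0)\le\sum_{\lambda\ne\lambda_0}X(\lambda)e^{-\kappa|\lambda-\lambda_0|^2/2}\le\tfrac12X(\lambda_0),
$$
which proves the claim.

Finally, let $\chi$ be a non-trivial unitary character of $\Lambda$. By (4.4), there is a non-zero $H\in V_\chi$ with $H=\sum\mu(\gamma)H(\,\cdot\,\gamma)$. Right translations are unitary on $V_\chi$ for the norm $(\sum_i|H(t_i)|^2)^{1/2}$. By strict convexity, $H$ is invariant under right translation by the support of $\mu$, and hence by $\Gamma$. Thus $H$ is a non-zero constant, which is impossible since $\chi$ is non-trivial. ∎

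**Example 4.2.** Every cocompact Fuchsian group contains a surface group of finite index, so Theorem 4.1 applies to it. For $n\ge2$, the theorem applies to the cocompact arithmetic lattices defined by Hermitian forms over CM fields. These have subgroups of finite index with positive first Betti number, a result going back to Kazhdan [14]. In particular, every finitely supported generating walk on such a lattice has a singular hitting measure.

## Appendix A. Kernel estimates

In this appendix, we derive Lemma 2.4 from the Forelli–Rudin estimate [22, Prop. 1.4.10]. It states that, for $t>-1$ and $\beta>0$,
$$
\int_{\mathbb B}\frac{\delta(a)^t\,dV(a)}{|1-\langle z,a\rangle|^{n+1+t+\beta}}\lesssim\delta(z)^{-\beta}, \tag{A.1}
$$
where $V$ is Euclidean volume.

*Proof of Lemma 2.4.* Fix $z$, and write
$$
X(a)=\frac{\delta(a)}{|1-\langle z,a\rangle|},\qquad Y(a)=\frac{\delta(z)}{|1-\langle z,a\rangle|}.
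$$
By (2.2), these quantities change by bounded factors when $a$ moves a distance at most one. The balls of radius one about the points $y0$ have bounded overlap, and the invariant volume is $\delta(a)^{-n-1}dV(a)$. Hence (A.1) gives
$$
\sum_{y\in\Gamma}X(y0)^\alpha Y(y0)^\beta\lesssim1,\qquad\alpha>n,\ \beta>0, \tag{A.2}
$$
uniformly in $z$.

Let $v$ be a unit tangent vector at $z$. By (2.1), we have $|v|^2\le\delta(z)$ and $|\langle v,z\rangle|\le\delta(z)$. Both $|a-z|^2$ and $\delta(z)$ are at most $2|1-\langle z,a\rangle|$. Therefore
$$
|\langle v,a\rangle|\le|\langle v,z\rangle|+|v||a-z|\lesssim\big(\delta(z)|1-\langle z,a\rangle|\big)^{1/2}.
$$
Differentiating $k_a$, we get $\delta(a)^n|\nabla k_a(z)|\lesssim X^{2n}Y^{1/2}$. Moreover,
$$
e^{d(a,z)}\le2(XY)^{-1/2},\qquad
\delta(a)^s=\delta(z)^s(X/Y)^s\le\delta(z)^s\big(1+(X/Y)^\varepsilon\big).
$$
It follows that
$$
\delta(a)^{n+s}|\nabla k_a(z)|e^{\varepsilon d(a,z)}
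\lesssim\delta(z)^s\Big(X^{2n-\varepsilon/2}Y^{(1-\varepsilon)/2}+X^{2n+\varepsilon/2}Y^{(1-3\varepsilon)/2}\Big).
$$
Since $\varepsilon\le1/4$, the estimate (A.2) applies to both terms. ∎

## Appendix B. Absolutely continuous examples

We include the construction of Furstenberg [8] and Lyons and Sullivan [20] in the form needed for Corollary 3.5.

**Proposition B.1.** *Every cocompact lattice $\Gamma$ carries a generating measure $\mu$ with an exponential moment and with hitting measure $m$.*

*Proof.* Let $T$ be a finite generating set, and choose $R\ge R_0$ with $\ell\le R$ on $T$. For $d(z,a)\le R$, let $\sigma_z^a$ be the harmonic measure at $z$, for the Laplace–Beltrami operator, of the ball with centre $a$ and radius $R+1$. By Harnack's inequality, there is $\theta\in(0,1)$ such that $\sigma_z^a\ge\theta\sigma_{z'}^a$ whenever $z$ and $z'$ are within distance $R$ of $a$.

Put $m_z=k_zm$. The function $z\mapsto k_z(\xi)$ is harmonic for each $\xi\in S$, so $m_z=\int m_w\,d\sigma_z^a(w)$. Choose $y(z)\in\Gamma$ measurably, with $d(z,y(z)0)\le R$. Taking $a=z'=y(z)0$, we get
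$$
m_z=\theta\,y(z)m+(1-\theta)\int m_w\,d\rho_z(w),
$$
where $\rho_z$ is a probability measure supported within distance $2R+1$ of $z$. Iterating this identity gives $m_z=\mu_z\cdot m$, where $\mu_z$ is a probability measure on $\Gamma$ with
$$
\mu_z\{\gamma:d(z,\gamma0)>j(2R+1)\}\le(1-\theta)^j,\qquad j\ge0.
$$

The same inequality with $a=z=0$ and $z'\in T0$ gives
$$
m=\frac{\theta}{\#T}\sum_{t\in T}tm+(1-\theta)\int m_w\,d\rho(w),
$$
for a compactly supported probability measure $\rho$. Define
$$
\mu=\frac{\theta}{\#T}\sum_{t\in T}e_t+(1-\theta)\int\mu_w\,d\rho(w).
$$
This measure is generating, has an exponential moment, and satisfies $\mu\cdot m=m$. Hence $m=\mathbb E[k_{z_j}m]$ for all $j$. Almost surely, $k_{z_j}m$ converges weakly to the unit mass at $z_\infty$, and therefore $m=\nu$. ∎

## References

1. W. Ballmann and F. Ledrappier, *Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary*, Sémin. Congr. 1, Soc. Math. France, 1996.
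2. B. Bárány, M. Pollicott, and K. Simon, *Stationary measures for projective transformations: the Blackwell and Furstenberg measures*, J. Stat. Phys. 148 (2012).
3. S. Blachère, P. Haïssinsky, and P. Mathieu, *Harmonic measures versus quasiconformal measures for hyperbolic groups*, Ann. Sci. Éc. Norm. Supér. 44 (2011).
4. J. Bourgain, *Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity*, Lecture Notes in Math. 2050, Springer, 2012.
5. C. Connell and R. Muchnik, *Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces*, Geom. Funct. Anal. 17 (2007).
6. I. Daubechies, *Ten Lectures on Wavelets*, SIAM, 1992.
7. B. Deroin, V. Kleptsyn, and A. Navas, *On the question of ergodicity for minimal group actions on the circle*, Mosc. Math. J. 9 (2009).
8. H. Furstenberg, *Random walks and discrete subgroups of Lie groups*, Advances in Probability and Related Topics 1, Dekker, 1971.
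9. I. Gekhtman and G. Tiozzo, *Entropy and drift for Gibbs measures on geometrically finite manifolds*, Trans. Amer. Math. Soc. 373 (2020).
10. S. Gouëzel, *Martin boundary of random walks with unbounded jumps in hyperbolic groups*, Ann. Probab. 43 (2015).
11. S. Gouëzel, F. Mathéus, and F. Maucourant, *Entropy and drift in word hyperbolic groups*, Invent. Math. 211 (2018).
12. Y. Guivarc'h and Y. Le Jan, *Asymptotic winding of the geodesic flow on modular surfaces and continuous fractions*, Ann. Sci. Éc. Norm. Supér. 26 (1993).
13. V. Kaimanovich and V. Le Prince, *Matrix random products with singular harmonic measure*, Geom. Dedicata 150 (2011).
14. D. Kazhdan, *Some applications of the Weil representation*, J. Analyse Math. 32 (1977).
15. H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959).
16. P. Kosenko, *Fundamental inequality for hyperbolic Coxeter and Fuchsian groups equipped with geometric distances*, Int. Math. Res. Not. (2021).
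17. P. Kosenko, *On a complex-analytic approach to stationary measures on $S^1$ with respect to $PSU(1,1)$*, preprint, 2024.
18. P. Kosenko and G. Tiozzo, *The fundamental inequality for cocompact Fuchsian groups*, Forum Math. Sigma 10 (2022).
19. J. Li, F. Naud, and W. Pan, *Kleinian Schottky groups, Patterson–Sullivan measures, and Fourier decay*, with an appendix by J. Li, Duke Math. J. 170 (2021).
20. T. Lyons and D. Sullivan, *Function theory, random paths and covering spaces*, J. Differential Geom. 19 (1984).
21. R. Phillips and P. Sarnak, *Geodesics in homology classes*, Duke Math. J. 55 (1987).
22. W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.
23. C. Voisin, *Hodge Theory and Complex Algebraic Geometry I*, Cambridge University Press, 2002.
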